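# Stochastic Sandpile Model and Activated Random Walks: least likely configuration and large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stationary distribution of the driven-dissipative Stochastic Sandpile Model, and of Activated Random Walks, in a box of side $L$ in $\mathbb Z^d$, for any $d\ge1$. We first show that the least likely configuration has probability $\exp(-(\rho_s+o(1))L^d\log L)$, where $\rho_s$ is the limiting stationary density. This proves a law found numerically by Sadhu and Dhar in one dimension, and identifies its constant. We then prove a large deviation principle for the density profile, with speed $L^d\log L$ and rate function $\int(\rho_s-f)_+$. The main tool is a Ray–Knight type inequality for many walkers.

## 1 Introduction

The Stochastic Sandpile Model (SSM) [5, 13] and Activated Random Walks (ARW) [14] are two standard models of self-organized criticality. In the SSM, a site with at least two particles sends two of them to independently chosen uniform neighbours. In ARW, particles walk at rate $1$, fall asleep at rate $\lambda\in(0,\infty)$ when alone, and wake up when another particle arrives. In a finite box with absorbing boundary, repeatedly adding a particle and stabilising defines a Markov chain on configurations with at most one particle per site.

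For the deterministic Abelian sandpile, the stationary distribution is uniform on its support. For the stochastic models it is far from uniform, and little is known about the weights. Sadhu and Dhar [16] computed them numerically for the SSM on short intervals. They found that the ratio between the most likely configuration (the full one) and the least likely (the empty one) is fitted by
$$\exp\big(1.50-0.80\,L+0.94\,L\log L\big).$$
To our knowledge, this superexponential behaviour has not been proved, and its coefficient has not been explained.

The closest rigorous results concern ARW in one dimension. Hoffman, Johnson and Junge [7] proved that the stationary density converges to the critical density of the infinite system, and that deviations have probability at most $Ce^{-cL}$. Johnson, Junge and Meisel [8] transferred this bound to subintervals. Recent work on the SSM gives an exact sampling procedure [3] and the order of the mixing time on an interval [4]. See [12] for a survey of conjectures.

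We prove two results, for both models and in every dimension. Theorem 2.3 establishes the law observed by Sadhu and Dhar and shows that its coefficient is the stationary density. Theorem 2.4 gives the large deviations of the whole density profile. It shows that low densities are superexponentially unlikely, and that each missing particle costs a factor $L^{-1+o(1)}$.

## 2 Definitions and main results

### 2.1 A common description of the two models

A *state* on a finite set $\Lambda\subset\mathbb Z^d$ consists of particle numbers $\eta(x)\in\mathbb N$ and *marks* $\omega(x)\in\{0,1\}$, with $\omega\le\eta$. A site is *unstable* if $\eta(x)>\omega(x)$. *Toppling* an unstable site sends one particle to a uniform neighbour, and particles leaving $\Lambda$ disappear. Whenever a particle arrives or is added at $y$, the mark of $y$ is updated:

- in the SSM, it is flipped;
- in ARW, it is replaced by an independent Bernoulli variable of parameter $p=\lambda/(1+\lambda)$.

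For the SSM we set $p=1/2$. This is the description of half-topplings by active and sleeping particles from [3]. For ARW, the mark records whether the last particle left at the site will fall asleep before it jumps. A stable state has $\omega=\eta$, and we identify it with $\eta\in\{0,1\}^\Lambda$.

The successive jumps and marks at each site can be sampled in advance, and we call these sequences the *stacks*. After $n$ arrivals, a site $x$ may have toppled up to $\eta_0(x)+n-\omega_n(x)$ times, a nondecreasing function of $n$. The usual Abelian property [14] follows. Given the stacks and the added particles, all stabilising sequences topple each site equally often, no sequence topples it more often, and these numbers are nondecreasing in the added particles.

### 2.2 Exact sampling and stationary density

Let $\pi_\Lambda$ be the stationary distribution in a cube $\Lambda$. It is invariant under adding a particle at any given site and stabilising [3, 11]. The *full state* has $\eta\equiv1$ and independent Bernoulli($p$) marks.

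**Theorem 2.1** (Campailla–Forien [3] for the SSM, Levine–Liang [11] for ARW). *Adding any fixed configuration of particles to the full state and stabilising gives a sample of $\pi_\Lambda$.*

Let $V=\{1,\dots,L\}^d$ and $\pi_L=\pi_V$. Let $\mathcal M$ be the compact space of measurable functions $f:[0,1]^d\to[0,1]$, with the weak topology. The *profile* of $\eta$ is $f_\eta(u)=\eta(\lceil Lu\rceil)$.

**Proposition 2.2.** *There is $\rho_s\in[p,1]$ such that, under $\pi_L$, the profile converges in probability to the constant $\rho_s$.*

For ARW with $d=1$ this is known [7, 8]. Appendix A proves the general case.

### 2.3 The least likely configuration

**Theorem 2.3.** *For both models and every $d\ge1$, the empty configuration $\mathbf 0$ satisfies*
$$\pi_L(\mathbf 0)=\exp\big(-(\rho_s+o(1))L^d\log L\big).$$
*The same estimate holds for $\min_\eta\pi_L(\eta)$ and for $\min_\eta\pi_L(\eta)/\max_\eta\pi_L(\eta)$.*

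### 2.4 Large deviations of the profile

**Theorem 2.4.** *For both models and every $d\ge1$, the profile under $\pi_L$ satisfies a large deviation principle in $\mathcal M$ with speed $L^d\log L$ and rate function*
$$I(f)=\int_{[0,1]^d}\big(\rho_s-f(u)\big)_+\,du .$$

In particular, for $0<\rho<\rho_s$, the probability of having at most $\rho L^d$ particles is $L^{-(\rho_s-\rho+o(1))L^d}$.

### 2.5 Outline of the paper

A *macroscopic box* is an integer box in $V$ whose vertices lie within $O(1)$ of those of $LR$, where $R\subset[0,1]^d$ is a fixed closed box with nonempty interior. We write $\eta(U)=\sum_{x\in U}\eta(x)$. Section 4 deduces both theorems from the following bounds.

**Proposition 2.5** (upper bound). *If $U$ is a finite union of macroscopic boxes and $0\le\rho\le\rho_s$, then*
$$\pi_L\big(\eta(U)\le\rho|U|\big)\le L^{-(\rho_s-\rho)|U|+o(L^d)}.$$

**Proposition 2.6** (lower bound). *Let $U\subset\{x_1\le L-2\}$ be a finite union of macroscopic boxes whose limits are pairwise disjoint, with union $R$. For every neighbourhood $\mathcal N$ of $\rho_s\mathbb 1_{R^c}$,*
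$$\pi_L\big(\eta(U)=0,\ f_\eta\in\mathcal N\big)\ge L^{-\rho_s|U|-o(L^d)}.$$

Section 5 states the local estimates used in both proofs. Section 6 proves the upper bound with a many-particle version of a martingale of Sabot and Tarrès [15]. Section 7 proves the lower bound by emptying $U$ layer by layer. The appendices show that the local density stays close to $\rho_s$.

Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $d$, $p$ and the fixed boxes.

## 3 Comments and perspectives

### 3.1 The constant

The critical density of the one-dimensional SSM is estimated at $0.9489$ [6]. It is expected to equal $\rho_s$, and it agrees well with the coefficient $0.94$ in [16]. We neither use nor prove this equality. For ARW with $d=1$ it holds by [7].

### 3.2 Upper deviations

By Theorem 2.1, the full configuration has probability at least $p^{L^d}$. This is why $I$ vanishes above $\rho_s$. Upper deviations belong to the scale $L^d$, and we do not study them.

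## 4 Proof of Theorems 2.3 and 2.4

Call a *pair* two particles at one site in excess of its mark. If every arrival flips the mark, two topplings in the same direction move a pair by one step and change nothing else. In both models, a prescribed jump followed by a flip has probability at least $c$.

**Lemma 4.1.** *If $\eta\le\eta'$ are stable, then $\pi_L(\eta')\ge p^{L^d}\pi_L(\eta)$. Moreover, $\pi_L(\mathbf 0)\ge e^{-CL\eta(V)}\pi_L(\eta)$.*

*Proof.* We use the invariance of $\pi_L$ under additions. Adding $\eta'-\eta$ to $\eta$ produces the stable state $\eta'$ with probability at least $p^{L^d}$. Adding $\eta$ to $\eta$, with flips, turns each occupied site into a pair with mark $0$. Each pair can then leave $V$ by at most $2L$ prescribed topplings. ∎

*Proof of Theorem 2.3.* The upper bound is Proposition 2.5 with $U=V$ and $\rho=0$. Proposition 2.6 with $U=V\cap\{x_1\le L-2\}$ gives a configuration with at most $2L^{d-1}$ particles and probability at least $2^{-L^d}L^{-(\rho_s+o(1))L^d}$. Lemma 4.1 transfers this bound to $\mathbf 0$, and then to every configuration. Finally, $2^{-L^d}\le\max_\eta\pi_L(\eta)\le1$. ∎

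*Proof of Theorem 2.4.* Fix $f\in\mathcal M$ and $\varepsilon>0$. Choose a finite union of boxes $R$ with $\int_R(\rho_s-f)\ge I(f)-\varepsilon$. By Proposition 2.5, the neighbourhood $\{f':\int_Rf'<\int_Rf+\varepsilon\}$ has probability at most $L^{-(I(f)-3\varepsilon)L^d}$ for large $L$. Since $\mathcal M$ is compact, the upper bound for closed sets follows.

For the lower bound, fix a neighbourhood of $f$. For a fine enough partition into cubes $J$ and a small $\varepsilon$, it contains every profile whose average on each $J$ is within $\varepsilon$ of the average $f_J$ of $f$.

In each $J$ with $f_J<\rho_s$, place a concentric cube of volume fraction $(1-\varepsilon/4)(1-f_J/\rho_s)$. By Proposition 2.6 and Jensen's inequality, there is a configuration of probability at least $2^{-L^d}L^{-(I(f)+o(1))L^d}$ whose density in each $J$ is at most $f_J+\varepsilon/2$. Adding particles brings it into the neighbourhood, and Lemma 4.1 concludes the proof. ∎

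## 5 Local estimates

Let $P$ be the kernel of simple random walk and $\Delta=P-\mathrm{Id}$. For a cube $\Lambda$ of side $s$, let $\partial\Lambda$ be its outer boundary and $\bar\Lambda=\Lambda\cup\partial\Lambda$. Let $G_\Lambda$ be the Green function of the walk killed outside $\Lambda$, and $t_\Lambda=G_\Lambda1$. We use the standard bounds
$$\|\nabla G_\Lambda f\|_\infty\le Cs\|f\|_\infty,\qquad t_\Lambda\le Cs^2,\qquad \langle t_\Lambda,1\rangle\ge cs^{d+2},\qquad s^{-C}\le G_\Lambda\le Cs\ \text{ on }\Lambda^2,$$
together with the Harnack inequality and the gradient estimate for harmonic functions [10]. The *weighted density* in a cube $B$ is
$$D_B(\eta)=\langle t_B,\eta\rangle/\langle t_B,1\rangle .$$

### 5.1 Runs and procedures

A *run* in $\Lambda$ is a sequence of steps, each chosen using the past and independent auxiliary randomness. A step topples an unstable site, or adds a particle at a site adjacent to $\Lambda^c$, or stops the run. A *procedure* is a run that starts with $\eta_0\le2$ and stops at the latest when some site holds three particles. A procedure observed in a smaller cube, from a stopping time on, is again a procedure.

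At any time, $g(x)$ is the number of topplings made so far at $x$, and $S=\sum_xg(x)$. We write $\xi$ for the particles added so far. For $f$ vanishing outside $\Lambda$,
$$\langle f,\eta\rangle=\langle f,\eta_0+\xi\rangle+\langle g,\Delta f\rangle+M,\tag{1}$$
where $M$ is a martingale. If a martingale $M$ starts at $0$, changes only at topplings, and changes by at most $b(x)$ when $x$ topples, Azuma's inequality gives
$$\mathbb P\Big(\text{at some time }\ \langle g,b^2\rangle\le v\ \text{ and }\ |M|\ge\sqrt{2vk}\Big)\le2e^{-k}.\tag{2}$$

**Lemma 5.1.** *There is an integer $C_0=C_0(d)$ with the following property. Let $\Lambda$ be a cube of side $s\ge2$, and let $k,m\ge1$. Each statement below holds at all times, outside an event of probability $Cs^de^{-k}$.*

*(a) For a run in $\Lambda$, we have $|S-\langle t_\Lambda,\eta_0+\xi-\eta\rangle|\le Cs\sqrt{km}$ as long as $S\le m$.*

*(b) For a run in a set containing $\Lambda$, let $h$ be the harmonic extension to $\Lambda$ of $g|_{\partial\Lambda}$. Then $|g-h-G_\Lambda(\eta_0+\xi-\eta)|\le C\sqrt{ksm}$ on $\Lambda$, as long as $g\le m$ on $\bar\Lambda$.*

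*(c) For a procedure in $\Lambda$ and $x\in\Lambda$, we have $S<s^{C_0}(m+k)$ as long as $g(x)\le m$.*

*Proof.* Apply (1) and (2). For (a), take $f=t_\Lambda$. For (b), take $f=G_\Lambda(y,\cdot)$, for which $\sum_xb(x)^2\le CG_\Lambda(y,y)\le Cs$.

For (c), take $f=G_\Lambda(x,\cdot)-s^{-C}t_\Lambda$, with $C$ so large that $f\ge0$. When $S$ first reaches $s^{C_0}(m+k)$, we would have $s^{-C}S\le g(x)+Cs^{d+1}+Cs\sqrt{kS}$. If $g(x)\le m$, this is impossible for large $C_0$. ∎

### 5.2 The density near a toppling site

Let $\gamma=1/(100d)$. For an integer $\ell$, let $H=\lceil\ell^{2+\gamma}\rceil$. Given $\delta>0$ and an integer $A\ge2$, call a site $x$ *regular* in a state if every cube $B$ of side $\ell$ contained in $x+[-A\ell,A\ell]^d$ satisfies
$$D_B(\eta)\ge\rho_s-\delta,\qquad\text{and also }\ D_B(\eta)\le\rho_s+\delta\ \text{ if all sites of $B$ are stable.}$$

**Lemma 5.2.** *For all $\delta$ and $A$ there is $A'$ such that the following holds for large $\ell$. For every procedure in $\Lambda(x)=x+[-A'\ell,A'\ell]^d$, outside an event of probability $\exp(-\ell^{1/50})$, the site $x$ is regular at all times when $H\le g(x)\le AH$. If the procedure starts from the full state, the condition $g(x)\ge H$ can be dropped.*

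The proof is in Appendix B. In Sections 6 and 7 we take
$$\ell=\lfloor e^{\sqrt{\log L}}\rfloor .$$
Thus every fixed power of $\ell$ is $L^{o(1)}$, while $\exp(-\ell^{1/50})$ decays faster than every power of $L$.

## 6 Proof of Proposition 2.5: the upper bound

Stabilise the full state in $V$ as follows: topple a site with two particles if there is one, and otherwise the first unstable site in a fixed order. No site ever holds three particles, and the final configuration $\eta$ has law $\pi_L$. For the $i$-th toppling, define:

- $X_i$, the toppled site;
- $\theta_i\in\{0,1\}$, the number of particles it leaves at $X_i$;
- $r_i\ge1$, the number of topplings of $X_i$ from step $i$ onwards.

**Lemma 6.1.** *Let $\rho\in[0,1]$, and let $\varphi_0:\mathbb Z^d\to[1,L]$ be $K$-Lipschitz and equal to $L$ outside $V$. Then*
$$\mathbb E\bigg[\prod_{x\in V}\Big(\frac L{\varphi_0(x)}\Big)^{\rho-\eta(x)}\exp\Big(\sum_i\frac{\theta_i-\rho}{\varphi_0(X_i)^2+2r_i}\Big)\bigg]\le e^{C(1+K^2)L^d}.$$

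The next lemma says that the average of $\theta_i$ is essentially at least $\rho_s$. Its role is that of the superexponential replacement estimate of [9].

Fix a small $\delta>0$ and put $T=L^{d+4}$. Tile $\mathbb Z^d$ by *cells* $Q$ of side $\ell^5$, and let $Q^+$ be the cube of sites within sup-distance $\ell^6$ of $Q$. Call $Q$ *good* if the following holds for every time interval within the first $T$ topplings in $Q^+$. Write $g$ for the toppling counts during the interval and $N=\sum_{x\in Q}g(x)$. Then
$$\Big|g(x)-\frac N{|Q|}\Big|\le\delta\frac N{|Q|}+\ell^{C_1}\quad\text{for all }x\in\bar Q,\tag{3}$$
$$\sum_{i:\,X_i\in Q}\theta_i\ge(\rho_s-C_1\delta)N-\ell^{C_1},\tag{4}$$
where the sum is over the interval.

**Lemma 6.2.** *For a suitable $C_1=C_1(d)$ and large $L$, with probability at least $1-\exp(-L^d\log^2L)$, at most $\delta L^d/|Q|$ of the cells with $Q^+\subset V$ fail to be good.*

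We first deduce the proposition from these two lemmas.

*Proof of Proposition 2.5.* By Lemma 5.1(a) with $m=T$ and $k=L^{d+1}$, there are fewer than $T$ topplings, outside a negligible event. Assume this and the conclusion of Lemma 6.2. Put
$$\rho'=\rho_s-C_1\delta,\qquad\varphi_0(x)=\max\{1,\ L-\operatorname{dist}(x,U^c)/\delta\}.$$

Consider a good cell $Q$ on which $\varphi_0^2$ equals a constant $a$. For a toppling $i$ in $Q$, let $N_i$ be the number of topplings in $Q$ from step $i$ onwards. Let $N_*=\ell^{C_1+5d+1}$.

The topplings with $N_i<N_*$ have $r_i<N_*$, so the sum of $1/(a+2r_i)$ over them is at most $C|Q|\log\ell$. For the others, (3) gives
$$\Big|\frac1{a+2r_i}-\frac1{a+2N_i/|Q|}\Big|\le\frac{C\delta|Q|}{N_i},$$
and these errors sum to at most $C\delta|Q|\log L$. Summation by parts, with (4) applied to the intervals that end at the final time, gives
$$\sum_{i:\,X_i\in Q,\ N_i\ge N_*}\frac{\theta_i-\rho'}{a+2N_i/|Q|}\ \ge\ -\frac{\ell^{C_1}+N_*}{2N_*/|Q|}\ \ge\ -|Q|.$$

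At most $C\delta L^d$ sites lie outside such cells, and each contributes at least $-C\log L$. Hence
$$\sum_i\frac{\theta_i-\rho'}{\varphi_0(X_i)^2+2r_i}\ge-C\delta L^d\log L .$$
If also $\eta(U)\le\rho|U|$, then $\prod_x(L/\varphi_0(x))^{\rho'-\eta(x)}\ge L^{(\rho_s-\rho)|U|-C\delta L^d}$. Apply Markov's inequality and Lemma 6.1 with $\rho'$, then let $\delta\to0$. ∎

### 6.1 Proof of Lemma 6.1: a Ray–Knight inequality

Extend each $\varphi\in(0,\infty)^V$ by $L$ outside $V$, and let $\mathcal E(\varphi)=\frac12\langle\varphi-L,-\Delta(\varphi-L)\rangle$. As a function of the single coordinate $\varphi(x)$, this equals $\frac12\varphi(x)^2-\varphi(x)P\varphi(x)$ plus a constant.

Let $\tau_i$ be independent exponential variables of mean one, independent of the sandpile. Given $\Phi_0\in(0,\infty)^V$, define $\Phi_i$ by $\Phi_i^2=\Phi_{i-1}^2-2\tau_i\mathbb 1_{X_i}$. With $\eta_n$ the configuration after $n$ topplings, put
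$$W_n=e^{-\mathcal E(\Phi_n)}\prod_{x\in V}\Big(\frac{\Phi_n(x)}L\Big)^{\eta_n(x)}\prod_{i\le n}\Big(\frac{\Phi_{i-1}(X_i)}{\Phi_i(X_i)}\Big)^{\theta_i+1}.$$
Set $W_n=0$ once a coordinate of $\Phi_n^2$ has become nonpositive.

We claim that $W_n$ is a supermartingale. Suppose that step $n$ sends a particle from $x$ to $y$. Write $z=\Phi_{n-1}(x)$, $z'=\Phi_n(x)$ and $m=P\Phi_{n-1}(x)$. Then
$$\frac{W_n}{W_{n-1}}=e^{\tau_n-m(z-z')}\cdot\frac{\Phi_{n-1}(y)\,z'^{\,\theta_n}}{z^{\theta_n+1}}\cdot\Big(\frac z{z'}\Big)^{\theta_n+1}=e^{\tau_n-m(z-z')}\,\frac{\Phi_{n-1}(y)}{z'}.$$
This remains true when $y\notin V$, where $\Phi_{n-1}(y)=L$. Average over $y$, then over $\tau_n$, using $|d\tau_n|=z'\,dz'$. The conditional mean of the ratio is
$$\int_0^zme^{-m(z-z')}\,dz'\le1,$$
which proves the claim.

By Fatou's lemma, the final value of $W$ has mean at most $W_0$. Multiply this inequality by $\prod_x(L/\Phi_0(x))^\rho$ and integrate over $\Phi_0$. For each realisation, change variables from $\Phi_0$ to the final field $\varphi$, which ranges over all of $(0,\infty)^V$. The Jacobian is
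$$\prod_x\frac{\varphi(x)}{\Phi_0(x)}=\prod_i\frac{\Phi_i(X_i)}{\Phi_{i-1}(X_i)}.$$
We obtain
$$\mathbb E\int e^{-\mathcal E(\varphi)}\prod_x\Big(\frac L{\varphi(x)}\Big)^{\rho-\eta(x)}\prod_i\Big(\frac{\Phi_{i-1}(X_i)}{\Phi_i(X_i)}\Big)^{\theta_i-\rho}d\varphi\ \le\int e^{-\mathcal E(\varphi)}\prod_x\Big(\frac{\varphi(x)}L\Big)^{1-\rho}d\varphi.\tag{5}$$

Since $\varphi/L\le e^{(\varphi-L)/L}$, the right side is bounded by the Gaussian integral
$$(2\pi)^{L^d/2}\det(-\Delta|_V)^{-1/2}\exp\big(\langle t_V,1\rangle/(2L^2)\big)\le e^{CL^d}.$$
Here we used that $-2d\Delta|_V$ is a positive definite integer matrix, so its determinant is at least $1$.

On the left side, keep only the unit cube $\varphi_0\le\varphi\le\varphi_0+1$, where $\mathcal E(\varphi)\le C(1+K^2)L^d$. Apply Jensen's inequality to the $\tau_i$, conditionally on the sandpile. Let $\Gamma_r$ be a sum of $r$ independent exponentials of mean one. The identity $\mathbb E[F(\Gamma_r)-F(\Gamma_{r-1})]=\mathbb E F'(\Gamma_r)$ gives
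$$\mathbb E_\tau\log\frac{\Phi_{i-1}(X_i)}{\Phi_i(X_i)}=\mathbb E\frac1{\varphi(X_i)^2+2\Gamma_{r_i}}=\frac1{\varphi(X_i)^2+2r_i}+O(r_i^{-2}).$$
The errors sum to $O(L^d)$. Replacing $\varphi$ by $\varphi_0$, in this sum and in the product over $x$, costs a bounded factor per site. The lemma follows. ∎

### 6.2 Proof of Lemma 6.2: the density seen by a toppling

We first show that, for every procedure in $Q^+$,
$$\mathbb P(Q\text{ is not good})\le\exp(-\ell^{7d}).\tag{6}$$
We use (2) and Lemma 5.1 with $k=\ell^{8d}$. This allows union bounds over all starting times and all values of $m$, of which there are polynomially many in $L$.

*Proof of (3).* Fix $x_0\in Q$. By Lemma 5.1(c), $g\le\ell^C(g(x_0)+1)$ on $Q^+$. Apply Lemma 5.1(b) to $Q^+$ without its outermost layer. It gives a nonnegative harmonic function $h$ with
$$|g-h|\le\ell^C\sqrt{g(x_0)+1}\le g(x_0)/\ell+\ell^{C'}.$$
By the Harnack inequality and the gradient estimate, $h=(1+O(1/\ell))h(x_0)$ on $\bar Q$. This proves (3), with an exponent depending only on $d$. We enlarge $C_1$ below.

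*Proof of (4).* Let $\tilde P=(\mathrm{Id}+P)/2$ and $n=\lceil\ell^2/\delta^2\rceil$. Put
$$\kappa=\tilde P^n(0,\cdot),\qquad a=\tfrac12\sum_{j<n}\tilde P^j(0,\cdot),$$
so that $\Delta a=\kappa-\mathbb 1_0$. Let $\Psi$ be the sum of $a(x-y)$ over all unordered pairs of distinct particles in $Q$, where $x,y$ are their positions. Then $0\le\Psi\le\ell^C$. Only topplings in $\bar Q$ change $\Psi$, each by at most $Cn$.

If the toppled site $x\in Q$ is at distance more than $n+1$ from $Q^c$, the conditional mean change of $\Psi$ is
$$\sum_y\big(\eta(y)-\mathbb 1_x(y)\big)\Delta a(x-y)=(\kappa*\eta)(x)-\kappa(0)-\theta_i .$$
By (3), the other sites of $\bar Q$ topple at most $Cn\ell^{-5}N+\ell^C$ times in total. We have $n^2\ell^{-5}\to0$ and $\kappa(0)\to0$. By (2), the martingale part of $\Psi$ is at most $\delta N+\ell^C$ in absolute value. Therefore
$$\sum_{i:\,X_i\in Q}\theta_i\ge\sum_{i:\,X_i\in Q}(\kappa*\eta_{i-1})(X_i)-2\delta N-\ell^C,\tag{7}$$
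where $\eta_{i-1}$ is the configuration just before toppling $i$.

Translating $\kappa$ by $O(\ell)$ changes it by $O(\ell/\sqrt n)=O(\delta)$ in total variation. So $(\kappa*\eta)(x)$ is within $C\delta$ of the $\kappa$-average of the weighted densities in the cubes of side $\ell$ around $x$. Choose $A\ge1/\delta$ so large that $\kappa$ gives mass at least $1-\delta$ to $[-(A-1)\ell,(A-1)\ell]^d$. Then $(\kappa*\eta)(x)\ge\rho_s-C\delta$ whenever $x$ is regular.

Cut the topplings of $x\in Q$ into consecutive batches of size $AH$. Say that a batch *fails* if $x$ is not regular just before one of its topplings other than the first $H$. By Lemma 5.2, each batch fails with conditional probability at most $\exp(-\ell^{1/50})$. So more than $k$ batches fail with probability at most $(T\exp(-\ell^{1/50}))^k\le e^{-k}$.

Outside this event, in every interval, $x$ is regular before all but $\delta g(x)+\ell^C$ of its topplings. Together with (7), this proves (4), and hence (6).

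*Many cells.* Consider cells $Q_1,\dots,Q_m$ whose cubes $Q_j^+\subset V$ are pairwise disjoint and non-adjacent. Given the history in $Q_j^+$, let $v_j$ be the supremum, over all ways of continuing the procedure there, of the probability that $Q_j$ is not good.

A toppling inside $Q_j^+$ affects only $v_j$, and does not increase it in mean. A toppling outside all these cubes adds a particle to at most one of them. Given the jump, this is a permitted step there, so again no $v_j$ increases in mean. Thus $\prod_jv_j$ is a supermartingale. By (6), all $m$ cells fail to be good with probability at most $\exp(-m\ell^{7d})$.

The cells split into $(3\ell)^d$ families with this separation property. If more than $\delta L^d/|Q|$ cells are not good, one family contains at least $\delta L^d/(3\ell^6)^d$ of them. This has probability at most $2^{L^d}\exp(-c\delta\ell^dL^d)$, which proves the lemma. ∎

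## 7 Proof of Proposition 2.6: the lower bound

Let $U^1,\dots,U^m$ be the boxes, numbered from left to right if $d=1$. Stabilise the full state as in Section 6. Then, for each box in turn, add two particles at a fixed site and stabilise again. The final law is $\pi_L$, whatever the toppling order. We choose an order and a new law $\tilde{\mathbb P}$ under which the boxes are emptied one after the other, and then bound the likelihood ratio.

### 7.1 Subharmonic functions

Suppose that $U^1,\dots,U^{k-1}$ have been emptied. Write $U^k=\{j_0,\dots,j_1\}\times F$, where $F$ is a point if $d=1$. Let
$$F_j=\{j\}\times F,\qquad U_j=F_{j_0}\cup\dots\cup F_j,\qquad E_j=U^1\cup\dots\cup U^{k-1}\cup U_j .$$
Let $d_j$ be the graph distance to $U_j$. It is convex, and hence subharmonic.

If $d=1$, put $h_j=d_j$. All further topplings will occur at sites $x\ge j_0$, so the earlier intervals stay empty.

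If $d\ge2$, we need $h_j$ to vanish on the earlier boxes too. Choose $r>0$ small enough that the $3rL$-neighbourhoods of the boxes, in sup-distance, are disjoint. Let $\psi(x)$ be the probability that the walk from $x$ leaves $[-L,2L]^d$ before entering the $rL$-neighbourhood of $U^1\cup\dots\cup U^k$.

The function $\psi$ is subharmonic in $V$. It is at least $c$ outside the $2rL$-neighbourhood of these boxes. The usual Hölder estimate near a box gives $|\nabla\psi|\le L^{-c}$ on $V$.

Let $\hat d_j$ equal $d_j$ on the $3rL$-neighbourhood of $U^k$, the graph distance to $U^{k'}$ on that of each $U^{k'}$ with $k'<k$, and $0$ elsewhere. Put
$$h_j=\max\{\hat d_j,\ CL\psi\},$$
with $C$ so large that the second term dominates outside the $2rL$-neighbourhoods.

In every dimension, these functions have the following properties, with $\bar h=C'L$.

- **(H1)** We have $Ph_j\ge h_j$ in $V$. The zero set of $h_j$ is $E_j$, or $U_j$ if $d=1$. Elsewhere in $\bar V$, we have $1\le h_j\le\bar h$, and $h_j$ is at least $c$ times the distance to its zero set.
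- **(H2)** At distance at least $L^\delta/2$ from $E_j$, we have $|\nabla h_j|/h_j\le L^{-c(\delta)}$.
- **(H3)** For $j<j_1$, we have $h_j=1$ on $F_{j+1}$, and $h_j/h_{j+1}\le d_j/d_{j+1}$ wherever $h_{j+1}>0$.

### 7.2 Sweeping a box

The two added particles form a pair at a corner of $F_{j_0+1}$. For $j=j_0,\dots,j_1$ we perform two phases.

*Forced phase $j$.* All jumps are prescribed, and every arrival flips the mark. If $j>j_0$, the pair first steps from $F_j$ to $F_{j+1}$. It then follows a Hamiltonian path of $F_{j+1}$, reversing direction from one layer to the next.

Suppose the pair is at $y$ and $y-e_1$ is occupied. Send one particle of the pair to $y-e_1$ and the other to $y+e_1$. The site $y-e_1$ now has two particles and mark $0$. Send both to $y$, where they form the pair again.

This phase empties $F_j$ using $O(L^{d-1})$ topplings. It stays in $V$ because $j_1+2\le L$.

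*Free phase $j$.* Stabilise everything except the pair, with jump probabilities
$$P(x,y)\,h_j(y)/Ph_j(x)$$
and the usual rule for the marks. When $j=j_1$, stabilise the pair as well. Whenever a particle lands on a site that was already occupied, not counting a retained pair, topple that site next.

No particle enters $E_j$ during this phase. At distance more than $2$ from $E_j$, no site ever holds three particles.

In a free phase, each moving particle performs a reversible walk with conductances $h_j(x)h_j(y)\in[1,\bar h^2]$, on a graph connected to $V^c$. Its mean exit time is at most $L^C$. So the total number of topplings is at most $L^C$, with $\tilde{\mathbb P}$-probability tending to $1$.

### 7.3 The density during the sweep

**Lemma 7.1.** *Fix a small $\delta>0$. With $\tilde{\mathbb P}$-probability tending to $1$, at the end of every free phase, $|D_B(\eta)-\rho_s|\le\delta$ for every cube $B$ of side $\ell$ at distance at least $2L^\delta$ from $E_j\cup V^c$.*

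*Proof.* Take $A=2$ in Lemma 5.2, and fix $x$ with $\Lambda(x)\subset V$. Observe the evolution in $\Lambda(x)$ from the very beginning, stopping before the first forced phase whose set $E_j$ comes within $L^\delta$ of $x$. This is a procedure started from the full state, except that its jumps are biased. By (H2), the jump probabilities are within a factor $1+L^{-c(\delta)}$ of uniform.

Start a window at time $0$, and another each time the number of topplings of $x$ reaches a multiple of $H$. Each window lasts for $2H$ topplings of $x$.

Suppose first that the jumps in $\Lambda(x)$ are uniform. By Lemmas 5.1(c) and 5.2, outside probability $2\exp(-\ell^{1/50})$, a window contains fewer than $\ell^{C_0+3}$ topplings in $\Lambda(x)$ and satisfies the conclusion of Lemma 5.2. A violation of either property is detected within the first $\ell^{C_0+3}$ topplings. Over these topplings, the bias multiplies probabilities by at most $2$.

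A union bound over the sites and the polynomially many windows shows that, with probability tending to $1$, each $x$ is regular throughout its observation. The cubes in the statement are stable at the end of a free phase, so the lemma follows. ∎

On this event, and for small $\delta$, the final configuration has $\eta(U)=0$ and $f_\eta\in\mathcal N$.

### 7.4 The likelihood ratio

We bound the ratio of the $\mathbb P$-probability to the $\tilde{\mathbb P}$-probability of a history in the event of Lemma 7.1. The forced phases contribute at least $e^{-CL^d}$.

For the box $U^k$, let $\eta_j^-$ and $\eta_j^+$ be the configurations before and after free phase $j$. Put
$$Z_j(\eta)=\prod_{x\in V}\big(h_j(x)/\bar h\big)^{\eta(x)} .$$
A free jump from $x$ to $y$ contributes $Ph_j(x)/h_j(y)\ge h_j(x)/h_j(y)$. These factors telescope, and $h_j\le\bar h$ at the exit points. So free phase $j$ contributes at least $Z_j(\eta_j^-)/Z_j(\eta_j^+)$.

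By (H1), $Z_{j_0}(\eta_{j_0}^-)\ge e^{-CL^d}$ and $Z_{j_1}(\eta_{j_1}^+)\le1$. It remains to bound $Z_{j+1}(\eta_{j+1}^-)/Z_j(\eta_j^+)$ for $j<j_1$.

The net effect of forced phase $j+1$ is to move the particles of $F_{j+1}$, where $h_j=1$, to sites where $h_{j+1}\ge1$. Moreover, $d_j=d_{j+1}+1$ when $x_1>j$, and $d_j=d_{j+1}$ otherwise. By (H3),
$$\log\frac{Z_j(\eta_j^+)}{Z_{j+1}(\eta_{j+1}^-)}\le\sum_{x_1>j,\ x\notin F_{j+1}}\frac{\eta_j^+(x)}{d_{j+1}(x)}.$$
We split this sum into four parts.

- Sites outside the cylinder $\mathbb Z\times F$, and sites with $d_{j+1}\ge cL$, contribute $O(L^{d-1})$. This covers the sites near the earlier boxes.
- Sites of the cylinder with $d_{j+1}\le3L^\delta$ contribute at most $C\delta|F|\log L$.
- The remaining sites within $3L^\delta$ of $V^c$ contribute $o(L^{d-1}\log L)$.
- On the rest of the cylinder, the weight is $1/(x_1-j-1)$, which varies by a factor $1+o(1)$ on the scale $\ell$. Averaging Lemma 7.1 over translates of $B$ bounds this part by $(\rho_s+2\delta)|F|\log L$.

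Summing over $j$ and over the boxes, the likelihood ratio is at least $e^{-CL^d}L^{-(\rho_s+C\delta)|U|}$. The event of Lemma 7.1 has $\tilde{\mathbb P}$-probability at least $1/2$ for large $L$. Letting $\delta\to0$ proves Proposition 2.6. ∎

## A Appendix: proof of Proposition 2.2

Theorem 2.1 describes a small cube after any *fixed* input. The input that it actually receives depends on its own stacks. In one dimension, [8] handles this by a union bound over all inputs. In general there are too many inputs, so we approximate them by a smaller family.

### A.1 Comparison with a fixed input

Consider a run with $\eta_0\le2$, and a cube $B$ of large side $\ell$ in its domain, in which the run adds no particles. Let $\ell^{-1/5}\le\varepsilon\le1$. For $w:\partial B\to[0,\ell^{2.1}]$, define
$$\xi_w^\pm(y)=\Big\lfloor\sum_{x\in\partial B}P(x,y)\big(w(x)\pm2\varepsilon\ell^2\big)_+\Big\rfloor,\qquad y\in B.$$
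Add $\xi_w^\pm$ to the initial state in $B$ and stabilise $B$ alone, using the same stacks as the run. Let $\eta^\pm$ be the result and $S^\pm$ the number of topplings. Put
$$Y_{B,w}^\pm=\frac{\langle t_B,\eta_0+\xi_w^\pm\rangle-S^\pm}{\langle t_B,1\rangle}.$$
These variables depend only on the initial state and the stacks in $B$.

**Lemma A.1.** *(a) For each $w$, we have $|Y_{B,w}^\pm-D_B(\eta^\pm)|\le\varepsilon$ outside probability $\exp(-\ell^{1/20})$.*

*(b) Outside one event of probability $\exp(-\ell^{1/20})$, the following holds for all $w$ and all times at which $|g-w|\le\varepsilon\ell^2$ on $\partial B$:*
$$D_B(\eta)\ge Y_{B,w}^+-C\varepsilon,\qquad\text{and }\ D_B(\eta)\le Y_{B,w}^-+C\varepsilon\ \text{ if $B$ is stable.}$$

*Proof.* We have $\sum_{x\in\partial B}\sum_{y\in B}P(x,y)t_B(y)=|B|$. Hence
$$\langle t_B,\xi_w^+\rangle\le C\ell^{d+2.1},\qquad\langle t_B,\xi_w^+-\xi_w^-\rangle\le C\varepsilon\ell^{d+2}.$$
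Use Lemma 5.1(a) in $B$, with $k=\ell^{0.1}$ and $m=\lceil\ell^{d+2.2}\rceil$. While the input is at most some $\xi_w^+$, the number of topplings cannot reach $m$. The error term is $O(\ell^{d/2+2.15})=o(\varepsilon\ell^{d+2})$. This proves (a).

By (2), while $g(x)\le2\ell^{2.1}$, the number of jumps from $x\in\partial B$ to $y\in B$ is $P(x,y)g(x)+O(\ell^{1.1})$. At the times considered in (b), the actual input therefore lies between $\xi_w^-$ and $\xi_w^+$. By the Abelian property, the number of topplings in $B$ is at most $S^+$, and at least $S^-$ if $B$ is stable. Lemma 5.1(a), applied to the run observed in $B$, now gives (b). ∎

### A.2 Concentration

Let $D_L$ denote $D_V(\eta)$ under $\pi_L$. Together with Proposition 2.2, we prove that for every $\delta>0$ and large $L$,
$$\mathbb P(|D_L-\rho_s|>\delta)\le\exp(-L^{1/40}).\tag{8}$$

First, every site $x$ is occupied with probability at least $p$. To see this, stabilise the full state but topple $x$ only when it holds at least two particles. This evolution ignores the marks at $x$, so the final mark is Bernoulli($p$). If it equals $1$, the state is stable with $x$ occupied. Thus $\mathbb E D_L\ge p$.

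Let $u$ be the final toppling counts for the full state in $V$. Lemma 5.1(b), with $m=CL^2$ and $k=L^{0.1}$, gives
$$\|u-G_V(1-\eta)\|_\infty\le L^{1.6}\tag{9}$$
outside probability $\exp(-L^{1/20})$.

**Step 1: a two-scale inequality.** Let $1\le1/\varepsilon\le K\le L^{1/50}$ and $\ell=\lfloor L/K\rfloor$. The functions $G_V(1-\eta)$ lie between $0$ and $CL^2\le\ell^{2.1}$, and are $CL$-Lipschitz. So there is a deterministic family $\mathcal W$ of at most $\exp((CK^2/\varepsilon)^{d+1})$ functions such that, on (9), $u$ is within $\varepsilon\ell^2$ of some $w\in\mathcal W$.

For fixed $w$, the variables $Y_{B,w}^-$ of disjoint cubes are independent. By Theorem 2.1 and Lemma A.1(a),
$$\mathbb P(Y_{B,w}^->\rho+\varepsilon)\le\mathbb P(D_\ell>\rho)+e^{-\ell^{1/20}}.\tag{10}$$

Up to $O(1/K)$, the quantity $D_V(\eta)$ is an average of $D_B(\eta)$ over translates of $B$, with weights at most $CL^{-d}$. Shifting $B$ by at most $\varepsilon\ell$ changes $D_B$ by $O(\varepsilon)$. Suppose that $D_V(\eta)>\rho+C\varepsilon$ with $C$ large, and that the exceptional events of (9) and Lemma A.1(b) do not occur. Then one of $(C/\varepsilon)^d$ fixed grids contains at least $\varepsilon K^d$ cubes $B\subset V$ with $Y_{B,w}^->\rho+\varepsilon$. A union bound gives, for $\rho\in[0,1]$ and large $L$,
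$$\mathbb P(D_L>\rho+C\varepsilon)\le e^{(CK^2/\varepsilon)^{d+1}}\Big(\mathbb P(D_\ell>\rho)+e^{-\ell^{1/20}}\Big)^{\varepsilon K^d}+e^{-L^{1/25}}.\tag{11}$$
Using $Y^+$ gives the same inequality for lower tails.

**Step 2: iteration.** Suppose that $\liminf_\ell\mathbb P(D_\ell>\rho)=0$, and fix a small $\delta>0$. Choose a large $n_0$. Then choose a large $\ell_0$ for which $\mathbb P(D_{\ell_0}>\rho)$ is sufficiently small. We claim that, whenever $n=L/\ell_0\ge n_0$,
$$\mathbb P\big(D_L>\rho+\delta(2-1/\log n)\big)\le\exp(-n^{1/30}).$$

For $n\le n_0^2$, use (11) with $K=n$ and $\varepsilon=\delta/C$. For larger $n$, use induction on $L$, with $K=n^{1/(150(d+1))}$ and $\varepsilon=K^{-1/2}$. The threshold increases by at least $c\delta/\log n\ge C\varepsilon$ between the two scales. The first factor in (11) is at most $\exp(Cn^{1/60})$, and the second is at most $\exp(-cK^{0.4}n^{1/30})$. This proves the claim.

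Thus $\mathbb P(D_L>\rho+2\delta)=o(\exp(-L^{1/40}))$. The same argument applies to lower tails.

Define
$$\rho_s=\inf\{\rho\in[0,1]:\ \liminf_L\mathbb P(D_L>\rho)=0\}\ \ge\ p .$$
The upper half of (8) follows. For fixed $K$ and $\varepsilon$, a union bound over $\mathcal W$ in (10) shows that any given cube of side $\lfloor L/K\rfloor$ has $D_B(\eta)\le\rho_s+C\varepsilon$ with probability tending to $1$. Averaging over translates, we conclude that every limit law of $f_\eta$ is supported on $\{f\le\rho_s\}$.

**Step 3: the value $\rho_s$ is typical.** We use that a nearly extremal odometer has very few possible shapes. Rigidity at an extremal value is also exploited in stochastic homogenization [1]. We need the following theorem of Birman and Solomjak [2]: for $\alpha\in(0,1)$, the unit ball of $W^{2,2d}((0,1)^d)$ can be covered by $\exp(C\alpha^{-d/2})$ balls of radius $\alpha$ in the uniform norm.

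Let $v_f$ solve $-\frac1{2d}\sum_i\partial_i^2v_f=1-f$ in the unit cube, with zero boundary values. The Lipschitz bound and the Arzelà–Ascoli theorem show that $L^{-2}G_V(1-\eta)(\lceil L\,\cdot\rceil)-v_{f_\eta}$ tends to $0$ in the uniform norm, uniformly in $\eta$. They also show that $f\mapsto v_f$ is continuous from $\mathcal M$ to the uniform norm. Put
$$\mathcal F_r=\Big\{f\in\mathcal M:\ f\le\rho_s,\ \int(\rho_s-f)\le r\Big\}.$$

The limiting weight in $D_L$ is positive inside the cube. So the definition of $\rho_s$ and Step 2 give $\beta(r)>0$ such that
$$\liminf_L\pi_L(f_\eta\in\mathcal N)\ge\beta(r)\quad\text{for every neighbourhood $\mathcal N$ of }\mathcal F_r.\tag{12}$$

By odd reflection and the Calderón–Zygmund inequality, $\{v_f:f\in\mathcal F_r\}$ lies in a ball of $W^{2,2d}$ of radius $Cr^{1/(2d)}$. For large $K$, it therefore has an $\varepsilon/(2K^2)$-net of size at most $\exp(Cr^{1/4}\varepsilon^{-d/2}K^d)$.

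Suppose that $\mathbb P(D_\ell<\rho_s-\delta)\ge4q>0$ for infinitely many $\ell$. Take $\varepsilon=c\delta$ and $r\le cq\varepsilon$. Fix a large integer $K$, put $L=K\ell$, and divide $V$ into $K^d$ cubes of side $\ell$. For a small enough $\mathcal N$ and large $\ell$, the event $f_\eta\in\mathcal N$ and (9) imply two things:

- $u$ is within $\varepsilon\ell^2$ of a rescaled element $w$ of the net;
- all but $qK^d$ of the cubes have $D_B(\eta)\ge\rho_s-\varepsilon$.

By Lemma A.1(b), these cubes have $Y_{B,w}^-\ge\rho_s-\delta/2$, outside an event of vanishing probability. For fixed $w$, the cubes violate this inequality independently, each with probability at least $3q$. Apply Hoeffding's inequality and let $\ell\to\infty$ along the subsequence. By (12),
$$\beta(r)\le\exp\big((Cr^{1/4}\varepsilon^{-d/2}-q^2)K^d\big).$$
For small $r$, this is false when $K$ is large.

Hence $\mathbb P(D_\ell<\rho_s-\delta)\to0$ for every $\delta>0$. Step 2 for lower tails now completes (8), and shows that every limit law of the profile is supported on $\{f\ge\rho_s\}$. This proves Proposition 2.2. ∎

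## B Appendix: proof of Lemma 5.2

We first show that a large input erases the initial state. For the SSM, this uses the parity walk from [3], whose characters are studied in [4] (see also [5]).

**Lemma B.1.** *Let $B$ be a cube of large side $\ell$, in any state with $\eta_0\le2$. Let $\xi$ be supported on the sites of $B$ adjacent to $B^c$, with $\ell^{2+\gamma/2}\le G_B\xi\le\ell^{2.1}$ on $B$. Add $\xi$ and stabilise. The result lies in any given set $\mathcal A$ with probability at most $3\pi_B(\mathcal A)+\exp(-\ell^{1/20})$.*

*Proof.* Split $\xi=\xi'+\xi''$ as evenly as possible, so that $G_B\xi'$ and $G_B\xi''$ are at least $\ell^{2+\gamma/2}/3$. Add $\xi'$, and topple only sites with at least two particles.

By Lemma 5.1(b) with $m=2\ell^{2.1}$ and $k=\ell^{0.1}$, outside probability $\exp(-\ell^{1/20})$, every site topples at least $G_B\xi'-t_B-\ell^{1.7}\ge3$ times. Each site has then received a particle and holds exactly one. For ARW, the marks are now independent Bernoulli($p$) variables, and Theorem 2.1 concludes the proof.

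For the SSM, let the particles of $\xi''$ walk out of $B$ one at a time. Each visit flips a mark. For $E\subset B$, let $\chi_E(z)$ be the mean of $(-1)^{\#\text{visits to }E}$ for the walk from $z$ killed outside $B$. The Fourier coefficient at $E$ of the law of the resulting marks has modulus $\prod_z|\chi_E(z)|^{\xi''(z)}$.

Let $E^\circ$ be the set of sites of $E$ with a neighbour in $B\setminus E$. From $x\in E^\circ$, stepping to such a neighbour and back has probability $q_0=(2d)^{-2}$ and reverses the sign. Hence $|\chi_E(x)|\le(1-q_0)/(1+q_0)$.

The walk from $z$ hits $E^\circ$ with probability at least $c\ell^{-2}\sum_{x\in E^\circ}G_B(z,x)$. So the Fourier coefficient has modulus at most $\exp(-c\ell^{\gamma/2}|E^\circ|)$.

For $j\ge1$, at most $(4\ell)^{dj}$ sets have $|E^\circ|=j$. Only $\emptyset$ and $B$ have $E^\circ=\emptyset$. The moduli therefore sum to at most $3$, so the law of the marks is at most $3$ times the uniform law. Theorem 2.1 concludes the proof. ∎

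*Proof of Lemma 5.2.* Here constants may depend on $\delta$ and $A$. Let $\Lambda_j$ be the cube of radius $2^{j+1}A\ell$ around $x$. Put $J=3C_0+9$, and take $\Lambda(x)=\Lambda_{J+1}$. We consider the times at which $g(x)\le AH$, and write $m_j=1+\max_{\bar\Lambda_j}g$.

Apply Lemma 5.1 with $k=\ell^{0.1}$. By part (c), $m_J\le\ell^{C_0+4}$. By part (b) and a union bound over $m$, for each $j\le J$,
$$|g-h_j-G_{\Lambda_j}(\eta_0-\eta)|\le\ell^{0.6}\sqrt{m_j}\quad\text{on }\Lambda_j,\tag{13}$$
where $h_j\ge0$ is harmonic. These statements hold outside probability $\exp(-\ell^{1/20})$.

The Harnack inequality gives
$$m_j\le C\big(H+\ell^{0.6}\sqrt{m_{j+1}}\big).$$
So if $m_{j+1}\le\ell^a$ with $a\ge2.1$, then $m_j\le\max\{CH,\ell^{a-0.4}\}$. Iterating gives $m_1\le CH$.

Now use (13) with $j=1$. On $\Lambda_0$, the function $g$ is within $\ell^{1.7}$ of a $C\ell^{1+\gamma}$-Lipschitz function. If $g(x)\ge H$, the Harnack inequality also gives $g\ge cH$ on $\Lambda_0$.

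Let $\varepsilon$ be a small multiple of $\delta$. At all times with $H\le g(x)\le AH$, the function $g$ is then within $\varepsilon\ell^2$, on $\Lambda_0$, of a member of a deterministic family $\mathcal W$. We can take
$$|\mathcal W|\le\exp(C\ell^{\gamma d}\log\ell),\qquad cH\le w\le CH\ \text{ for all }w\in\mathcal W .$$

For each relevant cube $B$ and each $w\in\mathcal W$, the function $G_B\xi_w^\pm$ is within $2d$ of the harmonic extension of $w\pm2\varepsilon\ell^2$. So Lemma B.1 applies. With (8) and Lemma A.1(a), it gives
$$\mathbb P\big(|Y_{B,w}^\pm-\rho_s|>2\varepsilon\big)\le5\exp(-\ell^{1/40}).$$
Since $\gamma d=1/100$, we can take a union bound over $B$ and $w$. Lemma A.1(b) then shows that $x$ is regular at all these times.

If the procedure starts from the full state, let the functions in $\mathcal W$ take values in $[0,CH]$, and use Theorem 2.1 in place of Lemma B.1. The condition $g(x)\ge H$ is then unnecessary. ∎
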